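\documentclass[prd]{revtex4}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\Mel}{\mathcal M}
\newcommand{\Id}{\mathrm{Id}}

\begin{document}

\title{Chirikov's formula in the Nekhoroshev regime: a proof of normal diffusion inside the chaotic layer}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that Chirikov's formula gives the exact local diffusion rate at a simple resonance of an analytic nearly integrable Hamiltonian system with $n\ge3$ degrees of freedom. Ensembles of positive measure are placed inside the exponentially thin chaotic layer. They are followed for a number of separatrix passages that grows like a power of $1/\epsilon$. Under a non-degeneracy condition, their normalized actions converge to a Brownian motion as $\epsilon\to0$. The covariance is the random phase one, so that Chirikov's reduction factor equals one. It can be computed from the Melnikov integrals of the remainder $R$ of the optimal normal form whenever the outcome exceeds $\|R\|^b$ for some $b<4$. The exponents $2.5$ and $3$ reported in numerical studies lie in this range. We also show that the non-degeneracy condition is typical, with no second small parameter. The results concern the local coefficient and do not extend to exponentially long times.

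{\bf keywords}: Chirikov's theory--Nekhoroshev normal form--Arnold diffusion--separatrix map--invariance principle
\end{abstract}
\maketitle

\section{Introduction}

The present paper proves a connection, so far supported by numerical evidence, between two descriptions of the slow motion along a resonance of
\begin{equation}\label{ham}
H(I,\theta)=H_0(I)+\epsilon V(I,\theta),\qquad I\in\mathbb R^n,\quad\theta\in\mathbb T^n,\quad n\ge3 .
\end{equation}
These are i) Chirikov's formula for the diffusion coefficient \cite{Ch79}, and ii) the resonant normal forms of Nekhoroshev theory \cite{N77,P93}. For our purposes Chirikov's argument has three parts:

1) Near the `guiding' resonance, the system consists of a pendulum, $n-1$ rotators and a small remainder.

2) At each passage along the separatrix the actions receive a kick, given by Melnikov integrals. The largest harmonic, the `layer' resonance, creates a chaotic layer. The other, `driving', resonances move the orbits along it.

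3) The phases of successive kicks are assumed to be random. Their correlations are allowed for by an empirical `reduction factor' $F$.

Cincotta, Efthymiopoulos, Giordano and Mestre \cite{CEGM} proposed to apply point 2) to the remainder $R$ of the optimal normal form (see also \cite{MG97}). In one example with $n=3$, and with $F=1$, they compared the prediction $D_C$ with the measured coefficient $D$. They found $0.1\lesssim D/D_C\lesssim3.4$, a roughly linear growth of the variance, and $D\sim\|R\|^{2.5}$. An exponent near $3$ had been found in another model \cite{E08}. Guzzo, Efthymiopoulos and Paez \cite{GEP} later evaluated the Melnikov integrals by stationary phase. Their treatment is semi-analytic and retains a random phase assumption.

Rigorous stochastic limits are known in other settings. Random walks were built into Gevrey systems in \cite{MS04}. Diffusion limits for a priori unstable or a priori chaotic systems were obtained in \cite{KZZ,CG23,GKMR}, for measures carried by Cantor-like sets of orbits. For Lebesgue measure, the closest result is the central limit theorem of Blumenthal, De Simoi and Zhang \cite{BDZ} for $o(L^{1/4})$ iterates of the standard map with large parameter $L$. For analytic systems of the form (\ref{ham}), the preprint \cite{Gu26} addresses the generic existence of drifting orbits, without a rate, and \cite{CM26} constructs examples with nearly optimal splitting. We know of no earlier proof of point 3) for such systems, and of no criterion for the validity of the prescription of \cite{CEGM}.

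Our main results are the following:

i) {\it The diffusion is normal, and $F=1$} (Theorem \ref{t1}). All the $n-1$ adiabatic actions converge jointly to a Brownian motion, even when their diffusion rates differ by exponentially large factors.

ii) {\it The optimal normal form gives the right coefficient if $b<4$} (Theorem \ref{t2}). For non-degenerate amplitudes with $D_C\gtrsim\|R\|^b$, the order of magnitude agreement of \cite{CEGM} becomes $D/D_C\to1$.

iii) {\it The non-degeneracy needed in i) is typical} (Theorem \ref{t3}), for perturbations whose resonant and non-resonant parts have the same size.

The ensembles lie on the circulating side of the separatrix, and the time window is shorter than the time needed to cross the layer. We make no claim about the librating side, the edge of the layer, or the long-time coefficient.

The proof has two main steps. We first derive a separatrix map (cf.\ \cite{T02}) whose errors are exponentially small compared with the exponentially small kicks. The Fourier estimate used there is the usual one of splitting theory \cite{DGJS,LMS}. We then show that this map randomizes the phases, by a form of the method of standard pairs \cite{Do04,BDZ}.

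Section \ref{s2} gives the hypotheses and section \ref{s3} the normal forms. Section \ref{s4} defines the diffusion coefficients. Section \ref{s5} states and proves the theorems, and section \ref{s6} lists the conclusions. The separatrix map is derived in the appendix.

\section{Hamiltonian model and choice of resonance}\label{s2}

\subsection{Hamiltonian model}

Let $H_0$ and $V$ be real analytic near $\{I^r\}\times\mathbb T^n$, and let $m_G\cdot\nabla H_0(I^r)=0$ for a primitive integer vector $m_G$. Put $d=n-1$. After a unimodular change of variables, $\theta=(q,\varphi)\in\mathbb T\times\mathbb T^d$ with $q=m_G\cdot\theta$, and $\nabla H_0(I^r)=(0,\omega)$. We write
$$V=\bar V(I,q)+\mu\tilde V(I,q,\varphi),\qquad|\mu|\le1,$$
where $\tilde V$ has zero mean in $\varphi$. The parameter $\mu$ is not small. It may be set equal to one everywhere except in Theorem \ref{t3}.

Set $\delta=\epsilon^{1/2}$ and $I-I^r=\delta\,(p,J)$, and measure time in units of $1/\delta$. The Hamiltonian becomes
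\begin{equation}\label{scaled}
\mathcal H=\nu\cdot J+\bar Z(p,q,J)+\mu\tilde V,\qquad \nu=\omega/\delta,\qquad \bar Z=Z_0+O(\delta).
\end{equation}
Here $Z_0$ is the sum of the quadratic part of $H_0$ at $I^r$ and of $v(q)=\bar V(I^r,q)$. A diffusion coefficient in these units must be multiplied by $\epsilon^{3/2}$ to return to (\ref{ham}).

\subsection{Choice of resonance}

We make two assumptions.

(H1) At $J=0$ we have $Z_0=p^2/2M_G+v(q)$ with $0<M_G<\infty$, and $v$ has a unique global maximum, which is non-degenerate.

(H2) For every $\eta>0$ there is $c_\eta>0$ such that $|k\cdot\omega|\ge c_\eta|k|^{1-d-\eta}$ for all $k\in\mathbb Z^d\setminus\{0\}$. Here $|k|=\sum|k_i|$.

A negative $M_G$ is handled by changing the sign of $H$, and almost every $\omega$ satisfies (H2). No convexity is needed. By (H1), the pendulum has a saddle with exponent $\Omega>0$ and two separatrix loops. We fix one of the loops.

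Below, $C$, $c$ and $\sigma$ are positive constants independent of $\epsilon$ and $\mu$, which may change from line to line. The symbol $o(1)$ refers to $\epsilon\to0$. Define
$$K=\epsilon^{-1/(2d)},\qquad |k|_\nu=|k|+|k\cdot\nu|,$$
and let $\kappa_1\le\dots\le\kappa_d$ be the successive minima of the norm $|\cdot|_\nu$ on $\mathbb Z^d$. By (H2), $\kappa_1\ge K^{1-o(1)}$. Minkowski's second theorem gives $\kappa_1\cdots\kappa_d\le C|\nu|\le CK^d$. Therefore
\begin{equation}\label{arith}
\kappa_i=K^{1+o(1)},\qquad |k\cdot\nu|=K^{1+o(1)}\ \text{ for }\ 0<|k|_\nu\le C\kappa_d,\qquad
\#\{|k|_\nu\le x\}\le(1+2x/\kappa_1)^d .
\end{equation}
The second relation follows from (H2), and the third by packing balls of radius $\kappa_1/2$. We also put
$$K_*=K^{1+1/(2d)},\qquad\zeta=\exp\big(-K^{1+1/(3d)}\big).$$
Then $|k\cdot\nu|\ge K^{1/2}$ for $0<|k|\le K_*$, and $K_*\delta\to0$. For any fixed $C$ and $c$ we have $e^{-cK_*}\ll\zeta^3$ and $\zeta\ll e^{-C\kappa_d}$.

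\section{Normal form construction}\label{s3}

i) {\it Averaging.} The classical iteration \cite{P93} will be used twice, with the following norms, $1\le\xi\le3$.

(a) For $f=\sum f_k(p,q,J)e^{ik\cdot\varphi}$, put $\|f\|_\xi=\sum\sup|f_k|\,e^{\xi\sigma|k|}$. The supremum is over the complex $\xi\sigma$-neighbourhood of a fixed real set $\{|p|\le p_0,\,J=0\}$ containing the loop. The linear Hamiltonian is $\mathcal L=\nu\cdot J$. Terms with $k=0$ are called normal.

(b) For $f=\sum f_{kjj'}(J)x^jy^{j'}e^{ik\cdot\varphi}$, put $\|f\|_\xi=\sum\sup_{|J|<\xi/K^2}|f_{kjj'}|\,(\xi/K)^{j+j'}e^{\xi\sigma|k|}$. Here $\mathcal L=\nu_0\cdot J+\Lambda_0xy$. Terms with $k=0$ and $j=j'$ are called normal.

The operator $\{\cdot,\mathcal L\}$ multiplies each term by its divisor, which is $ik\cdot\nu$ in case (a) and $ik\cdot\nu_0+(j-j')\Lambda_0$ in case (b). Cauchy's estimates give
\begin{equation}\label{bracket}
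\|\{f,g\}\|_\xi\le\frac{B\,\|f\|_{\xi'}\|g\|_{\xi''}}{(\xi'-\xi)(\xi''-\xi)},
\end{equation}
with $B=C$ in case (a) and $B=CK^2$ in case (b).

\begin{lemma}\label{l1}
Let all non-normal terms with $|k|\le K_0$ have divisors of modulus at least $\gamma$. Let $Z$ be normal, $\|Z\|_3\le z$ and $\|R\|_2\le\varrho$. Suppose that $K_0\ge C$ and $BK_0(z+K_0\varrho)\le c\gamma$. Then a finite product of Lie transforms takes $\mathcal L+Z+R$ to $\mathcal L+Z+Z'+R'$, where $Z'$ is normal, $\|Z'\|_1\le2\varrho$ and $\|R'\|_1\le e^{-cK_0}\varrho$. The norms of the generating functions add up to at most $2\varrho/\gamma$.
\end{lemma}

\begin{proof}
Start with $Z'=0$, $R'=R$ and $\xi=2$, and put $h=2/(\sigma K_0)$. At each step split $R'=R^0+R^1+R^2$ into the normal terms, the other terms with $|k|\le K_0$, and the tail. Solve $\{\mathcal L,\chi\}=-R^1$, so that $\|\chi\|_\xi\le\|R'\|_\xi/\gamma$. Apply $\exp L_\chi$, with $L_\chi=\{\cdot,\chi\}$, and add $R^0$ to $Z'$. The new remainder is
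$$R^2+(\exp L_\chi-1)(Z+Z'+R')-\sum_{j\ge2}L_\chi^{j-1}R^1/j!\,.$$
Iterating (\ref{bracket}) gives $\|L_\chi^jf\|_{\xi-h}\le j!\,(e^2B\|\chi\|_\xi/h^2)^j\|f\|_\xi$. The first bracket with $Z$ costs only one factor $1/h$, since $Z$ is bounded at $\xi=3$. Hence the norm of the new remainder at $\xi-h$ is at most
$$\big[e^{-2}+CB\gamma^{-1}(z/h+\varrho/h^2)\big]\|R'\|_\xi\le\tfrac12\|R'\|_\xi .$$
We perform $\lfloor1/h\rfloor$ steps.
\end{proof}

ii) {\it Resonant normal form.} By (H2), one Lie transform with a generating function of size $O(\delta)$ replaces $\mu\tilde V$ in (\ref{scaled}) by terms of size $O(\delta)$. We then apply case (a) with $Z=\bar Z$, $\varrho=C\delta$, $\gamma=\kappa_1/2$ and $K_0=c\kappa_1$. On a fixed complex neighbourhood $\mathcal D$ of $\{|p|\le p_0,\,J=0\}\times\mathbb T^n$ we obtain
\begin{equation}\label{nf}
\mathcal H=\nu\cdot J+Z(p,q,J)+R,\qquad Z=Z_0+O(\delta),\qquad\rho:=\sup_{\mathcal D}|R|\le e^{-c\kappa_1}.
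\end{equation}
This is the Nekhoroshev normal form at the optimal scale. Theorems \ref{t1} and \ref{t2} hold for any real analytic normal form satisfying (\ref{nf}), whichever algorithm produces it. We write $\|R\|$ for the supremum of $|R|$ over the real points of $\mathcal D$.

iii) {\it Good variables.} By Moser's theorem \cite{M56,CG94}, an analytic Hamiltonian with one degree of freedom takes, near a saddle, the form of a function of $w=xy$ in suitable canonical variables $(x,y)$. The change of variables is analytic in any parameters. Thus $Z=N_0(w,J)$ on a fixed polydisc, after a shift of $\varphi$ by a function of $(x,y,J)$. We orient the axes so that the loop leaves along $x>0$ and returns along $y>0$. The circulating orbits next to the loop then have $w>0$.

We have $\nu_0:=\nu+\partial_JN_0(0)=\nu+O(\delta)$ and $\Lambda_0:=\partial_wN_0(0)=\Omega+O(\delta)$. Hence the non-normal divisors with $|k|\le K_*$ are bounded below by a constant. Apply case (b) to the non-linear part of $N_0$, with $z=CK^{-4}$, $\varrho=C\rho$, $\gamma=c$ and $K_0=K_*$. The change of variables is $O(K^C\rho)$-close to the identity. For $|x|,|y|<1/K$, $|J|<1/K^2$ and $|{\rm Im}\,\varphi|<\sigma$ it gives, up to a constant,
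\begin{equation}\label{good}
\mathcal H=\mathcal N(Y)+O(\zeta^3\rho),\qquad Y=(w,J),\qquad \mathcal N=\Lambda w+\hat\nu\cdot J+O(|Y|^2),
\end{equation}
with $\Lambda=\Omega+O(\delta)$ and $\hat\nu=\nu+O(\delta)$. In particular, (\ref{arith}) also holds with $k\cdot\hat\nu$ in place of $k\cdot\nu$. From now on $Y$ refers to these variables. As in \cite{CEGM}, their role is to remove the bounded oscillations that hide the diffusion in the original actions.

Steps ii) and iii) are holomorphic in $\mu$ for $|\mu|\le6$, and real for real $\mu$. At $\mu=0$ all generating functions of Lie transforms vanish, and $R=0$.

\section{Diffusion estimates using Chirikov's theory}\label{s4}

Let $\Pi$ be the section $x=x_0:=1/(4K)$, with coordinates $(\varphi,Y)$. The next two propositions are proved in the appendix. In both, $C_0$ is any fixed constant.

\begin{proposition}\label{p1}
There are $\sigma_1>0$ and a real analytic function $S=\sum_{k\ne0}S_k(Y)e^{ik\cdot\varphi}$, holomorphic for $|{\rm Im}\,\varphi|<\sigma_1$ and $|Y|<K^{-C}$, such that
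\begin{equation}\label{fourier}
|S|\le K^C\rho,\qquad|S_k(Y)|\le e^{-\sigma_1|k|_\nu}+\zeta e^{-\sigma_1|k|},
\end{equation}
with the following property. An orbit that leaves $\Pi$ at $(\varphi,Y)$, with $|Y|\le K^{C_0}\rho$, comes back to the chart (\ref{good}) with a value $Y'=O(K^C\rho)$ satisfying
\begin{equation}\label{kick}
J'=J-\partial_\varphi S(\varphi,Y')+O(\zeta\rho),\qquad\mathcal N(Y')=\mathcal N(Y)+O(\zeta\rho).
\end{equation}
If $w'\ge\zeta$, it returns to $\Pi$ after a time $T(w')+O(\ln K)$, at the angle
\begin{equation}\label{phase}
\varphi'=\varphi+\varphi_c+\hat\nu\,T(w')+O(K^C\rho),\qquad T(w)=\Lambda^{-1}\ln(1/w),
\end{equation}
where $\varphi_c$ is a constant vector. The value of $Y$ on return may be used for $Y'$ in these formulae. For the normal form of section \ref{s3}, $S$ is holomorphic in $\mu$ and satisfies (\ref{fourier}) for $|\mu|\le6$.
\end{proposition}

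To define the Melnikov integrals, evaluate a function $f$ on the homoclinic orbit of $\nu\cdot J+Z$ with $J=0$ and initial angle $\varphi_0$. The coefficient of $e^{ik\cdot\varphi_0}$ has the form $f_k(t)=\Phi(t)e^{i\lambda_kt}$, with $\lambda_k=k\cdot\nu_0$. The function $\Phi$ converges exponentially as $t\to\pm\infty$. For $0<|k|\le K_*$ we put
\begin{equation}\label{mel}
\Mel_k[f]=\int_{-\infty}^{\infty}f_k(t)\,dt=\frac{i}{\lambda_k}\int_{-\infty}^{\infty}\dot\Phi(t)e^{i\lambda_kt}\,dt ,
\end{equation}
where the first integral is taken in the sense of Abel. The origins of time and phase are placed on $\Pi$. Other choices do not affect $|\Mel_k|$.

\begin{proposition}\label{p2}
For $0<|k|\le K_*$ and $|Y|\le K^{C_0}\rho$, we have $S_k(Y)=\Mel_k[R]+O(K^C\rho^2+\zeta\rho)$.
\end{proposition}

At a point $Y_*=(w_*,J_*)$ we now set $T_*=T(w_*)$ and define
\begin{equation}\label{D}
\Gamma=\sum_{k\ne0}kk^T|S_k(Y_*)|^2,\qquad
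\Gamma_C=\sum_{0<|k|\le K_*}kk^T|\Mel_k[R]|^2,\qquad D=\frac{\Gamma}{T_*},\qquad D_C=\frac{\Gamma_C}{T_*}.
\end{equation}
The matrix $\Gamma_C$ is the mean square of the Melnikov kick over uniformly distributed phases. Thus $D_C$ is Chirikov's formula with $F=1$, applied to the normal form. The matrix $D$ is the same formula with the exact amplitudes.

Fix $A\ge1$. We call a family of amplitudes $(u_k)$ {\it $A$-non-degenerate} if
\begin{equation}\label{nd}
|u_{k_i}|\ge e^{-A\kappa_i},\qquad i=1,\dots,d,
\end{equation}
for some linearly independent $k_1,\dots,k_d\in\mathbb Z^d$. By (\ref{fourier}), this asks the amplitudes to be as large as analyticity allows, up to the constant in the exponent.

Assume that $(S_k(0))$ is $A$-non-degenerate, and put $S_{\max}=\max_k|S_k(0)|\ge e^{-A\kappa_1}$. By (\ref{fourier}) there are constants $A_1\le A_2$, depending on $A$, such that the sets $\mathcal K_1=\{0<|k|_\nu\le A_1\kappa_1\}$ and $\mathcal K=\{0<|k|_\nu\le A_2\kappa_d\}$ satisfy
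\begin{equation}\label{tails}
\sum_{k\notin\mathcal K_1}|k|_\nu|S_k(Y)|\le e^{-\kappa_1}S_{\max},\qquad
\sum_{k\notin\mathcal K}|k||S_k(Y)|\le e^{-2A\kappa_d}.
\end{equation}
By (\ref{arith}), $\#\mathcal K_1\le(1+2A_1)^d$ and $\#\mathcal K=K^{o(1)}$. Let $s\ge2$ be a fixed bound for the number of $k$ with $|S_k(0)|\ge S_{\max}/K^2$. The value $s=(1+2A_1)^d$ always works. When a single layer resonance dominates, $s=2$.

\section{Statistical results. Comparison of all estimates}\label{s5}

\subsection{The ensembles}

Put $W=KS_{\max}$. Up to factors $K^{o(1)}$, the size of a kick in $w$ is $W$, and Chirikov's estimate of the width of the layer is $KW$. We work at any intermediate scale. Fix $0<\beta<1$ and let
$$r=K^\beta W,\qquad\mathcal B=[r,2r]\times[-r,r]^d .$$
An {\it ensemble at} $Y_*\in\mathcal B$ is a probability measure on $\Pi$ for which $w$ is uniform on $[w_*,w_*+W]$ and independent of $\varphi$, while $|J-J_*|\le W$. Lebesgue measure on an open box in $\Pi$ is an example. We write $(\varphi_j,Y_j)$ for the successive crossings of $\Pi$, and $J(t)$ for the value of $J$ at the latest crossing up to time $t$.

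\begin{theorem}\label{t1}
Assume (H1) and (H2). Fix $A$, $\beta$, $s$ as above and
$$0<a<\min\Big\{\frac{1-\beta}{12s},\,\frac\beta2\Big\},\qquad N=\lfloor K^a\rfloor .$$
Let $\epsilon\to0$ through values for which $(S_k(0))$ is $A$-non-degenerate. There are sets $\mathcal B'\subset\mathcal B$ of relative measure $1-o(1)$ such that, for any ensembles at points $Y_*\in\mathcal B'$, the process
\begin{equation}\label{proc}
(NT_*D)^{-1/2}\big[J(uNT_*)-J(0)\big],\qquad0\le u\le1,
\end{equation}
converges in law to the standard Brownian motion in $\mathbb R^d$. Its mean tends to $0$ and its covariance to $u\,\Id$. The eigenvalues $D_1\ge\dots\ge D_d$ of $D$ satisfy
\begin{equation}\label{eig}
e^{-3A\kappa_i}\le D_i\le e^{-c\kappa_i}.
\end{equation}
\end{theorem}

Thus the variance in any direction $e$ grows as $(e^TDe)\,t$. By (\ref{arith}), $\ln(1/D_i)=\epsilon^{-1/(2n-2)+o(1)}$ for every $i$.

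\subsection{Randomization of the phases}

We first study the model map
\begin{equation}\label{model}
\hat w_{j+1}=\hat w_j+g(\hat\varphi_j),\qquad t_{j+1}=t_j+T(W\hat w_{j+1}),\qquad\hat\varphi_j=\varphi_0+j\varphi_c+\hat\nu t_j,
\end{equation}
where
$$g(\varphi)=\frac{1}{\Lambda W}\sum_{k\in\mathcal K_1}i(k\cdot\hat\nu)S_k(0)e^{ik\cdot\varphi}.$$
Here $t_0=0$, the angle $\varphi_0$ is fixed, and $\hat w_0$ is uniform on $[w_*/W,\,w_*/W+1]$.

\begin{lemma}\label{l2}
Let $X(\varphi)=\sum_{k\in\mathcal K}a_ke^{ik\cdot\varphi}$ take values in $\mathbb R^d$, with $\sum a_ka_k^*\to\Id$. Then $N^{-1/2}\sum_{j\le uN}X(\hat\varphi_j)$, $0\le u\le1$, converges to the standard Brownian motion, together with its first two moments. The convergence is uniform in $\varphi_0$ and $w_*$.
\end{lemma}

\begin{proof}
Put $\alpha=(1-\beta)/6$, so that $2a<\alpha/s$. Let $g_j(t)$ and $X_j(t)$ be the values of $g$ and $X$ at $\varphi_0+j\varphi_c+\hat\nu t$. By (\ref{arith}), their derivatives of order $i=0,1,2$ are bounded by $K^{i+o(1)}$. In particular $K^\beta/2\le\hat w_j\le3K^\beta$ for $j\le2N$. Call an interval {\it long} if its length is at least $K^{-1+2\alpha}$.

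1) {\it Averages on a long interval.} For a non-zero $k$ with $|k|_\nu\le2A_2\kappa_d$, the mean of $e^{i(k\cdot\hat\nu)t}$ is $O(K^{-2\alpha+o(1)})$. Hence $X_j$ has mean $O(K^{-2\alpha+o(1)})$, and $X_jX_j^T$ has mean $\Id+o(1)$.

Let $P$ be the part of $g_j'$ coming from the harmonics with $|S_k(0)|\ge S_{\max}/K^2$. It has at most $s$ terms, and $|g_j'-P|\le1$. Its largest coefficient is at least $K^{1-o(1)}$. The same is therefore true of its root mean square on a long interval.

We use the Tur\'an--Nazarov inequality \cite{Na93}. If $P$ is a sum of $s$ exponentials with real frequencies and $E$ is a measurable subset of an interval $\mathcal I$, then $\sup_{\mathcal I}|P|\le(C|\mathcal I|/|E|)^{s-1}\sup_E|P|$. It follows that
\begin{equation}\label{small}
\big|\{t\in\mathcal I:|g_j'(t)|\le2K^{1-\alpha}\}\big|\le K^{-\alpha/s}|\mathcal I|\qquad\text{for every long }\mathcal I .
\end{equation}

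2) {\it Partitions.} We construct successively finer partitions $\mathcal P_j$, $j\ge1$, of the range of $\hat w_0$ into intervals, called active or discarded. On each active atom of $\mathcal P_j$:

(a) $t_j$ is a monotone function of $\hat w_0$ with a long image;

(b) $|d\hat w_j/dt_j|\le4\Lambda K^\beta$;

(c) $|dt_j/d\hat w_0|$ varies by a factor of at most $1+CK^{-\beta}+jK^{-\alpha+o(1)}$.

\noindent Since $dt_1/d\hat w_0=-1/(\Lambda\hat w_1)$, we may take $\mathcal P_1$ to consist of one active atom.

Given an active atom of $\mathcal P_j$, cut its image under $t_j$ into equal pieces of length between $h$ and $2h$, where $h=K^{-1-2\alpha}$. Keep a piece active if $|g_j'|\ge K^{1-\alpha}$ throughout it, and discard it otherwise. Discarded atoms are not cut again.

On each piece $g_j'$ varies by at most $K^{1-2\alpha+o(1)}$. By (\ref{small}) and (c), the discarded pieces have conditional probability at most $2K^{-\alpha/s}$. On an active piece, (b) gives
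$$\frac{dt_{j+1}}{dt_j}=1-\frac{d\hat w_j/dt_j+g_j'}{\Lambda\hat w_{j+1}}
=-\frac{g_j'}{\Lambda\hat w_{j+1}}\big(1+O(K^{-5\alpha})\big).$$
On this piece $\hat w_{j+1}$ varies by at most $K^{-2\alpha+o(1)}$. Thus the derivative is constant up to a factor $1+K^{-\alpha+o(1)}$, which proves (c) for $j+1$. The image has length at least $chK^{1-\alpha-\beta}=cK^{-1+3\alpha}$, which proves (a). Finally $d\hat w_{j+1}/dt_{j+1}=-\Lambda\hat w_{j+1}(1+o(1))$, which proves (b).

3) {\it Martingale approximation.} On each piece cut from an active atom of $\mathcal P_j$, let $\bar X_j$ be the value of $X_j$ at its midpoint. Elsewhere put $\bar X_j=0$. Then $\bar X_j$ is $\mathcal P_{j+1}$-measurable. On active atoms of $\mathcal P_j$ it differs from $X_j(t_j)$ by at most $K^{-2\alpha+o(1)}$. By 1), (a) and (c), on these atoms
$$|\mathbb E(\bar X_j|\mathcal P_j)|\le K^{o(1)}(K^{-\beta}+NK^{-\alpha})=o(N^{-1/2}),\qquad
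\mathbb E(\bar X_j\bar X_j^T|\mathcal P_j)=\Id+o(1).$$
The probability of being discarded within $2N$ steps is at most $4NK^{-\alpha/s}\to0$.

Consequently the martingale differences $N^{-1/2}[\bar X_j-\mathbb E(\bar X_j|\mathcal P_j)]$ tend to zero uniformly. Their conditional covariances, summed over $j\le uN$, tend to $u\,\Id$ in probability and in mean. These are the hypotheses of the martingale invariance principle \cite[Theorem 7.1.4]{EK}, so their partial sums converge to Brownian motion. The second moments converge by orthogonality.

The sums in the lemma differ from this martingale by $o(1)$ outside the discarded set, and by at most $N^{1/2}K^{o(1)}$ on it. Since $N^2K^{-\alpha/s+o(1)}\to0$, the difference tends to zero in $L^2$, uniformly in $u$.
\end{proof}

\subsection{Proof of Theorem \ref{t1}}

1) {\it The orbits follow the model.} Suppose that $|Y|\le4r$ in the maximum norm. Proposition \ref{p1} applies, since $r\le K^C\rho$. By Cauchy's estimates and (\ref{kick}),
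$$\Delta J=-\partial_\varphi S(\varphi,0)+O(K^C\rho|Y'|+\zeta),\qquad
\Lambda\,\Delta w=-\hat\nu\cdot\Delta J+O(K^C\rho|\Delta J|+\zeta),$$
where $\Delta Y=Y'-Y$. These relations give first $|Y'|\le K^C(S_{\max}+\rho|Y'|)$, and hence $|Y'|\le K^CS_{\max}$. Using (\ref{tails}) we then obtain
$$\Delta w=W\big[g(\varphi)+O(e^{-c\kappa_1})\big],\qquad|\Delta Y|\le K^{o(1)}W .$$
By induction, for all $j\le2N$ we have $w_j\ge r/2>\zeta$ and
\begin{equation}\label{stay}
|Y_j-Y_*|\le K^{a-\beta+o(1)}r .
\end{equation}

Start the model (\ref{model}) at the same $\varphi_0$ and at $\hat w_0=w_0/W$. By (\ref{phase}), the error $e_j=|w_j/W-\hat w_j|+|\varphi_j-\hat\varphi_j|$ obeys $e_{j+1}\le K^C(e_j+e^{-c\kappa_1})$. Since $N\ln K=o(\kappa_1)$, it remains below $e^{-c\kappa_1/2}$ for $j\le2N$.

The return times are $T_*+O(\ln K)$, and $c\kappa_1\le T_*\le C\kappa_1$. The number of crossings up to a time $t\le NT_*$ is therefore $t/T_*+O(1)$.

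2) {\it The amplitudes can be frozen.} The estimate of $\Delta J$ above is too crude for the weak driving harmonics, so we treat each harmonic separately. The $S_k$ are bounded for $|Y|<K^{-C}$, while $r\le e^{-c\kappa_1}$. Hence their Taylor polynomials $P_k$ at $0$, of degree $\ell=\lceil C\kappa_d/\kappa_1\rceil=K^{o(1)}$, satisfy
$$|S_k-P_k|\le e^{-2A\kappa_d}\qquad\text{for }|Y|\le4r .$$

Let $Q\not\equiv0$ be a polynomial of degree at most $\ell$. On almost every line parallel to the $i$-th axis it has at most $\ell$ complex zeros. At distance at least $rK^{-\beta/4}$ from them, $|\partial_iQ|\le\ell K^{\beta/4}r^{-1}|Q|$. So this inequality fails on at most a fraction $2\ell K^{-\beta/4}$ of $\mathcal B$.

Remove these exceptional sets for all $i$ and for all non-zero derivatives $Q$ of the $P_k$, $k\in\mathcal K$, including order zero. There are $K^{o(1)}$ such sets, so the remaining set $\mathcal B'$ has relative measure $1-o(1)$. At $Y_*\in\mathcal B'$, every derivative of $P_k$ of order $j$ is bounded by $(\ell K^{\beta/4}/r)^j|P_k(Y_*)|$. Taylor's formula and (\ref{stay}) give
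\begin{equation}\label{freeze}
|P_k(Y_j)-P_k(Y_*)|\le K^{a-3\beta/4+o(1)}|P_k(Y_*)|,\qquad|P_k(0)|\le\exp(K^{o(1)})\,|P_k(Y_*)| .
\end{equation}

3) {\it Eigenvalues.} The vectors $k_i$ of (\ref{nd}) belong to $\mathcal K$ by (\ref{tails}). By (\ref{freeze}), $|S_{k_i}(Y_*)|\ge\exp(-A\kappa_i-K^{o(1)})$. The Gram determinant of $k_1,\dots,k_i$ is a positive integer. Hence the $i$ non-zero eigenvalues of $\sum_{j\le i}k_jk_j^T$ are at least $K^{-C}$. This proves the lower bound in (\ref{eig}).

The vectors with $|k|_\nu<\kappa_i$ span a space of dimension at most $i-1$. On its orthogonal complement, (\ref{fourier}) bounds $\Gamma$ by $e^{-c\kappa_i}$. This proves the upper bound.

4) {\it The limit.} Put $a_k=-i\,\Gamma^{-1/2}k\,P_k(Y_*)$ for $k\in\mathcal K$. Since $\|\Gamma^{-1/2}\|\le e^{3A\kappa_d/2}$, errors of size $K^Ce^{-2A\kappa_d}$ stay exponentially small after this normalization. Therefore $\sum a_ka_k^*\to\Id$. By (\ref{kick}), (\ref{tails}), (\ref{freeze}) and step 1),
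$$\Gamma^{-1/2}(J_{j+1}-J_j)=X(\hat\varphi_j)+O(K^{a-3\beta/4+o(1)}).$$
The sum of these errors, divided by $N^{1/2}$, tends to zero because $a<\beta/2$. We have $NT_*D=N\Gamma$, and a bounded number of extra kicks is negligible. Lemma \ref{l2}, applied conditionally on $\varphi_0$, completes the proof. \qed

\subsection{Comparison with the optimal normal form}

\begin{theorem}\label{t2}
Assume (H1) and (H2), and fix $A\ge1$ and $b<4$. Suppose that, for a normal form (\ref{nf}), there are linearly independent $k_1,\dots,k_d$ with $|k_i|\le K_*$ and
\begin{equation}\label{crit}
|\Mel_{k_i}[R]|^2\ge\max\{e^{-2A\kappa_i},\,\|R\|^b\}.
\end{equation}
Let the good variables be constructed in a sufficiently narrow strip, depending on $b$. Then $(S_k(0))$ is $(A+1)$-non-degenerate, and Theorem \ref{t1} holds with $\mathcal B'=\mathcal B$. Moreover $D_C^{-1/2}DD_C^{-1/2}\to\Id$, so that $D$ may be replaced by $D_C$ in (\ref{proc}).
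\end{theorem}

\begin{proof}
Choose $\vartheta>0$ with $2(1-\vartheta)>b/2$. Apply the two-constants theorem to $R$ on half-discs in the complex lines through real points. It gives $|R|\le\|R\|^{1-\vartheta}$ on a narrower fixed neighbourhood. We use that neighbourhood as $\mathcal D$, so that $\rho\le\|R\|^{1-\vartheta}$.

By Proposition \ref{p2}, for $|Y|\le4r$ and $|k|\le K_*$,
$$|S_k(Y)-\Mel_k[R]|\le K^C\|R\|^{2(1-\vartheta)}+C\zeta\le e^{-c\kappa_1}\min_i|\Mel_{k_i}[R]| .$$
This proves the non-degeneracy. The Gram determinant argument gives $\|\Gamma_C^{-1/2}\|\le K^C/\min_i|\Mel_{k_i}[R]|$. The harmonics with $|k|>K_*$ are negligible by (\ref{fourier}). The triangle inequality in $\ell^2$ then gives $\Gamma_C^{-1/2}\Gamma\,\Gamma_C^{-1/2}\to\Id$.

The same estimate shows that $\Gamma^{-1/2}k\,S_k(Y)$ varies by at most $K^Ce^{-c\kappa_1}$ for $|Y|\le4r$. Steps 3) and 4) above therefore apply at every $Y_*\in\mathcal B$, with the constants $S_k(Y_*)$ in place of the $P_k$.
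\end{proof}

Condition (\ref{crit}) involves only the output of a normal form computation. Up to powers of $K$, its second part says that $D_C\ge\|R\|^b$ in every direction. The same use of the two-constants theorem gives $D_C\le\|R\|^{2-o(1)}$, so the relevant range is $2\le b<4$. Theorem \ref{t1} does not require (\ref{crit}).

The tensor (\ref{D}) differs in two respects from the scalar formula used in \cite{CEGM}.

i) Harmonics that differ by a multiple of $m_G$ have the same $k$ and the same frequency. They must be added before squaring, as in the coherent sums of \cite{GEP}. For $m_G=(2,-3,0)$ this applies to $(6,-4,-3)$ and $(4,-1,-3)$, two of the leading driving resonances of \cite{CEGM}.

ii) Motion across the layer is motion of $\hat\nu\cdot J$. In the Brownian limit, the part of $e\cdot J$ that is independent of it has the coefficient
$$D_e=e^TDe-\frac{(e^TD\hat\nu)^2}{\hat\nu^TD\hat\nu}.$$
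Suppose that the layer resonance $\pm l$ carries a fraction $1-\eta$ of $\hat\nu^TD\hat\nu$. The value of $D_e$ is unchanged if we subtract from $e$ the multiple of $\hat\nu$ that makes it orthogonal to $l$. The Cauchy--Schwarz inequality over $k\ne\pm l$ then shows that $D_e$ lies between $1-\eta$ and $1$ times
$$\frac1{T_*}\sum_{k\ne\pm l}\Big(e\cdot k-\frac{e\cdot l}{\hat\nu\cdot l}\,\hat\nu\cdot k\Big)^2|S_k(Y_*)|^2 .$$
This is the sum over the driving resonances, with the weight $(e\cdot k)^2$ corrected. By (\ref{arith}), the correction is in general of the same order as $e\cdot k$, up to factors $K^{o(1)}$.

\subsection{Typical perturbations}

It remains to show that (\ref{nd}) is satisfied. Let $\Mel_k^0=\Mel_k[\tilde V]$, $0<|k|\le K_*$, be the classical Melnikov integrals along the loop of $\nu\cdot J+\bar Z$. For $\mu$ of order one they need not approximate the $S_k$, but they do yield lower bounds. The use of an analytic parameter for such a purpose is familiar from small divisor problems \cite{PM03}.

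\begin{theorem}\label{t3}
Assume (H1) and (H2), and use the normal form of section \ref{s3}.

(i) Given $A$ and $\eta>0$, there is $A'$ with the following property. If $\epsilon$ is small and $(\Mel_k^0)$ is $A$-non-degenerate, then $(S_k(0))$ is $A'$-non-degenerate for all $\mu\in[-1,1]$ outside a set of measure at most $\eta$. This set may depend on $\epsilon$.

(ii) Let $\tilde V^0$ be analytic with zero mean in $\varphi$, let $\sigma_0>0$, and let
$$\tilde V=\tilde V^0+\sum_{m\in\mathbb Z,\;k\ne0}z_{mk}\,e^{-\sigma_0(|m|+|k|)}e^{i(mq+k\cdot\varphi)}.$$
Take the $z_{mk}$ uniform in the unit disc, and independent apart from $z_{-m,-k}=\bar z_{mk}$. There is $A$ such that, almost surely, $(\Mel_k^0)$ is $A$-non-degenerate for all small $\epsilon$.
\end{theorem}

\begin{proof}
(i) At $\mu=0$ we have $R=0$ and $S=0$. By Schwarz's lemma, $\rho\le|\mu|$, and $f(\mu)=S_k(0)/\mu$ is holomorphic and bounded by $1$ for $|\mu|\le6$.

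Differentiate (\ref{nf}) at $\mu=0$. This gives $\partial_\mu R=\tilde V+\{\nu\cdot J+\bar Z,\chi\}-\partial_\mu Z$, where $\chi$ is the sum of the $\mu$-derivatives of the generating functions. The bracket is a time derivative along the loop, so its Abel integral vanishes. The term $\partial_\mu Z$ has no harmonics with $k\ne0$. Dividing Proposition \ref{p2} by $\mu$ and letting $\mu\to0$, we find $|f(0)|=|\Mel_k^0|+O(\zeta)$. Thus $|f(0)|\ge e^{-A\kappa_i}/2$ for $k=k_i$.

Cartan's minimum modulus theorem \cite[Chapter I, Theorem 11]{Le} states the following. If $f$ is holomorphic and $|f|\le1$ for $|\mu|\le2e$, then
$$|f(\mu)|\ge|f(0)|^{3+\ln(3e/2\eta')}$$
for $|\mu|\le1$, outside discs whose radii add up to at most $4\eta'$. Apply it to $k_1,\dots,k_d$ with $\eta'=\eta/(10d)$, and also exclude $|\mu|<\eta'$.

(ii) Let $k$ realize one of the successive minima, and write $\kappa=|k|_\nu$. For a function $G(q)$ put $\mathcal J(G)=\Mel_k[Ge^{ik\cdot\varphi}]$. By (\ref{mel}), $|\mathcal J(e^{imq})|\le C(|m|+\kappa)$.

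On a fixed arc of the loop away from the saddle, we can use $q$ as a parameter. There the phase $\Theta(q)=k\cdot\varphi$ has derivatives of size $O(\kappa)$. Let $G$ be $e^{-i\Theta}$ times a fixed non-negative smooth bump supported in the arc. Then $\mathcal J(G)\ge c$.

The Fourier coefficients of $G$ are bounded. By integration by parts, they are $O(|m|^{-3})$ for $|m|>C\kappa$. These values of $m$ contribute only $O(1/\kappa)$ to $\mathcal J(G)$. Hence $|\mathcal J(e^{imq})|\ge c/\kappa$ for some $|m|\le C\kappa$. Now $\Mel^0_k$ is a complex affine function of this $z_{mk}$, with slope at least $e^{-C\kappa}$ in modulus. Therefore
\begin{equation}\label{ball}
{\rm Prob}\big(|\Mel_k^0|\le x\big)\le e^{C\kappa}x^2 .
\end{equation}

Consider a range $2^{-j-1}\le\delta\le2^{-j}$. Fix independent vectors $k_i$ realizing the minima $\kappa_i$ at $\delta=2^{-j}$. As $\delta$ decreases through the range, the norm $|\cdot|_\nu$ increases by a factor of at most $2$. So the argument for (\ref{ball}) applies to these vectors throughout the range.

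By (\ref{mel}), $|\partial_\delta\Mel^0_{k_i}|\le K^C$. Apply (\ref{ball}) with $x=2e^{-A\kappa_i}$ on a net of mesh $K^{-C}e^{-A\kappa_i}$. The probability that $|\Mel_{k_i}^0|<e^{-A\kappa_i}$ somewhere in the range is then at most $K^Ce^{(C-A)\kappa_i}$. For large $A$ this is summable in $j$, and the Borel--Cantelli lemma applies.
\end{proof}

For an explicit example take $H_0=\frac12\sum I_i^2$, $\bar V=\cos q$ and $\tilde V=(1-\cos q)\sum_{k\ne0}e^{-\sigma_0|k|}e^{ik\cdot\varphi}$. On the loop $1-\cos q=2/\cosh^2t$, so that
$$|\Mel_k^0|=\frac{2\pi|k\cdot\nu|\,e^{-\sigma_0|k|}}{\sinh(\pi|k\cdot\nu|/2)}\ge e^{-(\sigma_0+\pi/2)|k|_\nu}.$$
The hypothesis of (i) therefore holds for all small $\epsilon$.

\section{Conclusions}\label{s6}

We have studied ensembles of positive measure in the chaotic layer of a simple resonance, for analytic systems with any number $n\ge3$ of degrees of freedom. The conclusions are the following:

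1) For non-degenerate amplitudes, and over polynomially many passages, the good actions perform a Brownian motion. The randomness of the phases follows from the dynamics, and the reduction factor is $F=1$.

2) The eigenvalues of the diffusion tensor are determined, up to constants in the exponent, by the successive minima of $|k|+|k\cdot\omega|/\sqrt\epsilon$.

3) Under (\ref{crit}), Chirikov's formula on the optimal normal form is asymptotically exact. The threshold $b=4$ arises because the Melnikov approximation has an error quadratic in $R$, while $D$ is quadratic in the kicks. We have not shown that (\ref{crit}) holds generically.

4) The non-degeneracy needed in 1) and 2) holds for almost every non-resonant perturbation in the sense of Theorem \ref{t3}, for each small $\epsilon$, and for all its amplitudes $\mu$ outside a set of arbitrarily small measure.

5) The statements are asymptotic, and we give no numerical threshold for $\epsilon$. The behaviour at later times, when the orbits reach the edge of the layer, remains open here.

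\appendix
\section{Derivation of the separatrix map}

{\it Proof of Proposition \ref{p1}.} Steps 1)--3) are valid for complex $\mu$ as well.

1) {\it Energy--time variables.} Put $u=\ln(x/x_0)$ near the outgoing branch, and $u=\ln(x_0/y)$ near the incoming one. In both charts $(u,w)$ is a canonical pair. Define
$$E=\mathcal N(Y),\qquad\tau=u/\partial_w\mathcal N,\qquad\psi=\varphi-\tau\,\partial_J\mathcal N .$$
This change is generated by $u\,w(E,J)+\varphi\cdot J$. The flow of $\mathcal N$ is the translation in $\tau$, and $\Pi$ is the set $\tau=0$ of the outgoing chart.

2) {\it The passage along the loop.} Let $T_0=O(\ln K)$ be the time that the loop of $Z_0$ takes from $x=x_0$ to $y=x_0$. Let $\mathcal G$ be the time $T_0$ map of $\mathcal H$, written from the outgoing chart to the incoming one, on the domain
\begin{equation}\label{dom}
|\tau|<2\sigma_1,\qquad|{\rm Im}(\psi+\nu\tau)|<2\sigma_1,\qquad|(E,J)|<K^{-C}.
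\end{equation}

Suppose first that $R=0$. The passage then consists of two stretches in Moser's polydisc and of one stretch of bounded duration between them. In the polydisc the flow is explicit, and its rates differ from $\Omega$ and $\nu$ by $O(\delta+|Y|)=o(1/\ln K)$. The middle stretch is a regular perturbation of the flow of $\nu\cdot J+Z_0$. For small $\sigma_1$, the orbits thus stay well inside $\mathcal D$ and end in the incoming chart. The map preserves $(E,J)$ and commutes with the translations of $(\tau,\psi)$. So it is a shear, $(\tau,\psi)\mapsto(\tau,\psi)+\nabla S^0(E,J)$.

The vector field of $\nu\cdot J+Z$ has a bounded Lipschitz constant. By Gronwall's inequality, restoring $R$ moves the orbits by at most $Ce^{CT_0}\rho\le K^C\rho$. The charts move by the same amount. All the maps involved preserve the action integrals along the $\varphi$-cycles. On a slightly smaller domain, $\mathcal G$ therefore has a single-valued generating function
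$$\tau E'+\psi\cdot J'+S^0(E',J')+\tilde S(\tau,\psi,E',J'),\qquad|\tilde S|\le K^C\rho .$$
In particular $J=J'+\partial_\psi\tilde S$ and $E=E'+\partial_\tau\tilde S$. Conservation of $\mathcal H$ and (\ref{good}) give $\partial_\tau\tilde S=O(\zeta^3\rho)$. We define $S(\varphi,Y)$ as $\tilde S(0,\varphi,\mathcal N(Y),J)$ minus its mean. This proves (\ref{kick}).

3) {\it Fourier coefficients.} Let $\tilde S_k(\tau)$ be the coefficient of $e^{ik\cdot\psi}$ in $\tilde S$. Compute it on the torus $\psi=\varphi-\nu\tau$ with ${\rm Im}\,\varphi_j=-\sigma_1\,{\rm sign}\,k_j$, which lies in (\ref{dom}). This gives
$$|\tilde S_k(\tau)|\le\sup|\tilde S|\;e^{-\sigma_1|k|-(k\cdot\nu)\,{\rm Im}\,\tau},$$
and the same inequality holds for $\partial_\tau\tilde S$. Take $\tau_k=i\sigma_1\,{\rm sign}(k\cdot\nu)$ and write $\tilde S_k(0)=\tilde S_k(\tau_k)-\int_0^{\tau_k}\partial_\tau\tilde S_k\,d\tau$. Since $K^C\rho\le1$, we obtain (\ref{fourier}).

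4) {\it The passage near the saddle.} Let the orbit start on $\Pi$ with $|Y|\le K^{C_0}\rho$. At time $T_0$ it has $y=y_1(1+O(K^C\rho))$, for a constant $y_1$ comparable to $x_0$. Its angle is $\varphi$ plus a constant, up to $O(K^C\rho)$.

If $w'\ge\zeta$, then $x\ge\zeta$ from this time on, and (\ref{good}) gives
$$\dot Y=O(K^C\zeta^3\rho),\qquad\frac{d\ln x}{dt}=\Lambda+O(K^C\rho),\qquad\dot\varphi=\hat\nu+O(K^C\rho).$$
Thus $x$ grows from $w'/y$ to $x_0$ in the time $\Lambda^{-1}\ln(x_0y_1/w')+O(K^C\rho)$, which is at most $K^2$. This proves (\ref{phase}). During this time $Y$ changes by $O(\zeta^2\rho)$, which is absorbed in the error terms. \qed

\medskip
{\it Proof of Proposition \ref{p2}.} In this proof $J$ is the action in (\ref{nf}). The good action is $J+U$, where $U=O(K^C\rho)$ is holomorphic near the saddle. Write $\mathcal E$ for any quantity of size $O(K^C\rho^2+\zeta\rho)$. By (\ref{good}), $\{J+U,\mathcal H\}=O(\zeta\rho)$. Hence
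$$\{U,\nu\cdot J+Z\}=\partial_\varphi R+\mathcal E .$$

Restrict this identity to the unperturbed homoclinic orbit, for $t\le0$ and for $t\ge T_0$, and take the $k$-th coefficient. It becomes $\dot U_k=ikR_k+\mathcal E_k$.

For a function $f$ holomorphic in the chart, integration by parts bounds the Abel integral of $f_k$ over either half-line by $(\sup|\Phi|+\int|\dot\Phi|\,dt)/|\lambda_k|$. By Cauchy's estimate in $x$ or in $y$, this is at most $C\sup|f|$. Therefore
$$U_k(0)=ik\int_{-\infty}^0R_k\,dt+\mathcal E,\qquad U_k(T_0)=-ik\int_{T_0}^{\infty}R_k\,dt+\mathcal E .$$

Now take the true orbit that leaves $\Pi$ with $Y=0$. Over $[0,T_0]$ its good action changes by $U(T_0)-U(0)-\int_0^{T_0}\partial_\varphi R\,dt$. This orbit stays within $K^C\rho$ of the unperturbed one, so we may evaluate the expression on the latter with an error $\mathcal E$. Its $k$-th coefficient is then $-ik\Mel_k[R]+\mathcal E$.

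By (\ref{kick}), the same coefficient equals $-ikS_k(0)+\mathcal E$. Finally, (\ref{fourier}) and Cauchy's estimate give $S_k(Y)-S_k(0)=O(K^C\rho|Y|)=\mathcal E$. \qed

\begin{thebibliography}{99}
\bibitem{Ch79} B.~V.~Chirikov, Phys. Rep. {\bf 52}, 263 (1979).
\bibitem{N77} N.~N.~Nekhoroshev, Russ. Math. Surv. {\bf 32}(6), 1 (1977).
\bibitem{P93} J.~P\"oschel, Math. Z. {\bf 213}, 187 (1993).
\bibitem{CEGM} P.~M.~Cincotta, C.~Efthymiopoulos, C.~M.~Giordano and M.~F.~Mestre, Physica D {\bf 266}, 49 (2014); arXiv:1310.3158.
\bibitem{MG97} A.~Morbidelli and A.~Giorgilli, Physica D {\bf 102}, 195 (1997).
\bibitem{E08} C.~Efthymiopoulos, Celest. Mech. Dyn. Astron. {\bf 102}, 49 (2008).
\bibitem{GEP} M.~Guzzo, C.~Efthymiopoulos and R.~I.~Paez, J. Nonlinear Sci. {\bf 30}, 851 (2020); arXiv:1812.05430.
\bibitem{MS04} J.-P.~Marco and D.~Sauzin, Ergodic Theory Dynam. Systems {\bf 24}, 1619 (2004).
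\bibitem{KZZ} V.~Kaloshin, J.~Zhang and K.~Zhang, arXiv:1511.04835.
\bibitem{CG23} M.~J.~Capi\'nski and M.~Gidea, Comm. Pure Appl. Math. {\bf 76}, 616 (2023).
\bibitem{GKMR} M.~Guardia, V.~Kaloshin, P.~Mart\'{\i}n and P.~Roldan, arXiv:2603.19894.
\bibitem{BDZ} A.~Blumenthal, J.~De Simoi and K.~Zhang, Commun. Math. Phys. {\bf 374}, 187 (2020); arXiv:1806.06398.
\bibitem{Gu26} A.~Gulkanov, arXiv:2612.36634.
\bibitem{CM26} O.~Cosserat and J.-P.~Marco, arXiv:2612.22058.
\bibitem{T02} D.~Treschev, J. Nonlinear Sci. {\bf 12}, 27 (2002).
\bibitem{DGJS} A.~Delshams, V.~Gelfreich, \`A.~Jorba and T.~M.~Seara, Commun. Math. Phys. {\bf 189}, 35 (1997).
\bibitem{LMS} P.~Lochak, J.-P.~Marco and D.~Sauzin, Mem. Amer. Math. Soc. {\bf 163}, no.~775 (2003).
\bibitem{Do04} D.~Dolgopyat, Trans. Amer. Math. Soc. {\bf 356}, 1637 (2004).
\bibitem{M56} J.~Moser, Comm. Pure Appl. Math. {\bf 9}, 673 (1956).
\bibitem{CG94} L.~Chierchia and G.~Gallavotti, Ann. Inst. H. Poincar\'e Phys. Th\'eor. {\bf 60}, 1 (1994).
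\bibitem{Na93} F.~L.~Nazarov, St. Petersburg Math. J. {\bf 5}, 663 (1994).
\bibitem{EK} S.~N.~Ethier and T.~G.~Kurtz, {\it Markov Processes: Characterization and Convergence} (Wiley, 1986).
\bibitem{PM03} R.~P\'erez-Marco, Ann. of Math. {\bf 157}, 557 (2003).
\bibitem{Le} B.~Ya.~Levin, {\it Distribution of Zeros of Entire Functions} (Amer. Math. Soc., 1980).
\end{thebibliography}

\end{document}
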